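\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\head}[1]{\medskip\noindent{\it #1:}}
\begin{document}
\begin{center}
{\large\bf Floating of the extended states in the integer quantum Hall effect}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

The weak-field limit of the integer quantum Hall effect (IQHE) is determined
for electrons in the plane with short-range Lorentzian disorder of any fixed
strength, a continuum Lloyd model. Extended states are proved to exist however
weak the field $B$ is, and the lowest of their energies lies between
$c(\ln 1/B)^c$ and $CB^{-6}$. At fixed electron density, no extended state is
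occupied below a certain non-zero field.

\bigskip
We prove, in a microscopic model, that the extended states of the IQHE float up
to infinite energy as $B\to0$. Srivastava$^{1}$ argued that the number $n^E(B)$
of current-carrying electrons is a saw-tooth function of $B$. He left it to
experiment to find whether the saw-tooth dies out at $B=0$ or at some $B>0$,
and so to choose between (i) the floating proposed by Khmelnitskii and
Laughlin,$^{2}$ and (ii) the destruction of the extended states by a critical
disorder that vanishes with $B$.$^{3}$ We answer three questions. (A) Does every
bounded range of energies lose its extended states at a non-zero field? (B) Do
extended states then survive at higher energies? (C) Do they conduct on all
length scales? Each answer is yes.

The earlier evidence for floating comes from strong-field expansions,$^{4}$ and
from simulations and network models.$^{5}$ The existence of extended states was
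proved by Germinet, Klein and Schenker,$^{6}$ but for disorder that is weak
compared with the field, which excludes $B\to0$. For $B=0$, a recent preprint of
OpenAI$^{7}$ obtains pure point spectrum for the lattice Anderson model with
uniform disorder of any strength. It claims no bound uniform in energy, and it
treats neither a field nor the continuum. We know of no earlier proof of
floating to infinite energy. We use the absorbing ports and the one-port energy
identity of Ref.~7, and a Brownian representation of Lorentzian disorder that
also appears in work of Sabot.$^{8}$ Both are rederived below, and the theorem
of Ref.~7 is not assumed. The main new step is a counting argument that gives an
explicit length at which the conductance becomes small.

\head{The model and the result} Put $\hbar=2m=e=1$ and
$H_B=(-i\nabla-A)^2$ on $L^2(\mathbb R^2)$, with $A(\rr)=\frac B2(-r_2,r_1)$ and
$0\le B\le1$. The Landau levels are $(2l+1)B$, $l\ge0$. Let $b$ be a smooth real
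function supported in $(-1,1)^2$ and equal to 1 on $Q=(-\frac34,\frac34)^2$.
Every site $x\in\Z^2$ carries orbitals $f_p$, where $p=(x,m)$ and $m\in\Z^2$:
\[
f_p(\rr)=e^{iA(x)\cdot\rr}f_m(\rr-x),\qquad
f_m(\rr)=\frac{\sqrt\lambda\,b(\rr)}{(1+|m|)^{8}}
\,(\cos\pi m\cdot\rr+\sin\pi m\cdot\rr).
\]
Here $\lambda>0$ is the strength of the disorder. The Hamiltonian is
\[
H=H_B+V,\qquad V=\sum_xV_x=\sum_p\omega_p|f_p\rangle\langle f_p|, \tag{1}
\]
with independent $\omega_p$ of density $1/\pi(1+\omega^2)$, as in Lloyd's
model.$^{9}$ We use only that the $f_m$ are real, smooth and supported in
$(-1,1)^2$, and that their Sobolev norms satisfy
\[
\sum_m\|f_m\|_{H^2}^{1/2}<\infty,\qquad
\|\psi\|^2_{H^{-8}(Q)}\le C\sum_m|\langle f_m,\psi\rangle|^2. \tag{2}
\]
The second inequality follows from the Fourier series of $b\psi$.

Let $1_x$ be the indicator of the unit cell centred at $x$, and $1_X$ that of a
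set of cells. Distances between sites are in the maximum norm, $\|\cdot\|_q$ is
the Schatten norm, $\E$ is the disorder average, and $G(z)=(H-z)^{-1}$. We call
an energy $E$ {\it localized} if, for some $C,c>0$,
\[
\E\|1_xG(z)1_y\|^{1/4}\le Ce^{-c|x-y|} \tag{3}
\]
for all $x,y$ and all $z$ near $E$ with $\operatorname{Im}z>0$. This is the usual
fractional-moment condition.$^{10}$ It makes $\|G(E+i0)f_p\|$ almost surely
finite, and the $f_p$ span a dense subspace. The spectrum in the localized set
is therefore almost surely pure point, by the Simon--Wolff theorem.$^{11}$ All
other energies are called {\it extended}. They form a closed set $\Sigma(B)$.

At a localized energy, the Hall conductance $\sigma_H$ in units of $e^2/h$ is
the index of $PUP$ on the range of the Fermi projection $P$.$^{12}$ Here
$U=(r_1+ir_2)/|r_1+ir_2|$, and the sign is fixed so that a full Landau level
counts 1.

\medskip\noindent{\bf Theorem.} {\it For every $\lambda>0$ there are $C,c>0$
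with the following properties.
\begin{itemize}
\item[(A)] If $M\ge1$ and $0\le B\le\exp(-CM^C)$, every $E\le M$ is localized
and has $\sigma_H=0$.
\item[(B)] If $0<B\le1$ and $l$ is an integer with $2lB\ge CB^{-6}$, every $E$
with $|E-2lB|\le B/2$ is localized and has $\sigma_H=l$. Moreover $\Sigma(B)$
has a point within $B/2$ of $(2l+1)B$.
\item[(C)] If $E\in\Sigma(B)$, the Landauer conductance $g$ of a square ring of
width $L$, defined in (10), satisfies $\E g\ge c(1+|E|)^{-C}$ for every odd
$L\ge21$.
\end{itemize}
In particular, for all small $B>0$,}
\[
c\,(\ln 1/B)^c\le\min\Sigma(B)\le CB^{-6}.
\]

We first reduce localization to the smallness of $g$ on one scale. We then show
that $g$ becomes small at $B=0$, and switch on the field. Finally we locate the
plateaus and follow the Hall integer. Constants may change from line to line,
and $\Pi$ stands for any bound $C(1+|z|)^C$ with $C$ independent of $B$ and $L$.

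\head{Open and closed sites} The operator (1) is almost surely essentially
self-adjoint on $C_c^\infty$. Indeed, the sites where $\|V_x\|$ exceeds a large
constant are so rare that their 10-neighbourhoods do not percolate. Hence there
are compactly supported cutoffs $\chi_n\ge0$, equal to 1 on growing balls and
with bounded derivatives, which vary only far from these sites. If
$H^*\psi=\pm i\psi$, then
$\langle\psi,\chi_n\psi\rangle=|\operatorname{Im}\langle\chi_n\psi,H^*\psi\rangle|$.
By local elliptic regularity this is at most $C\int|\psi|^2$ over a fixed
neighbourhood of the support of $\nabla\chi_n$. It tends to zero, so $\psi=0$.

For a finite or cofinite set $Z$ of sites, define $H_Z$ by putting
$\omega_p=-i$ at all sites outside $Z$. We call those sites {\it open} and the
sites of $Z$ {\it closed}. Let $G_Z=(H_Z-z)^{-1}$ for $\operatorname{Im}z>0$, and
let $\Phi_X$ map a sequence $(c_p)$, indexed by the orbitals at $X$, to
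$\sum c_pf_p$. Taking imaginary parts shows that
\[
(H_Z-z)\psi=\varphi\quad\Longrightarrow\quad
\|\Phi_{Z^c}^*\psi\|^2\le\operatorname{Im}\langle\varphi,\psi\rangle. \tag{4}
\]
Hence the scattering matrix $S=1+2i\Phi_{Z^c}^*G_Z\Phi_{Z^c}$ is a contraction.

The phases $\zeta_p=(\omega_p+i)/(\omega_p-i)$ are independent and uniform on
the unit circle. Let $\zeta$ be their diagonal matrix. If a finite set $Y$ of
open sites is closed, the resolvent identity gives
\[
G_{Z\cup Y}=G_Z+2i\,G_Z\Phi_YR\,\Phi_Y^*G_Z,\qquad
R=(1-\rho\zeta S_{YY})^{-1}\rho\zeta, \tag{5}
\]
in the limit $\rho\uparrow1$. For $|\rho|<1$ the right side is the resolvent with
couplings $i(\rho\zeta_p+1)/(\rho\zeta_p-1)$ in $Y$. We need three observations.

(i) {\it Averaging.} For any contraction $S_{YY}$, fixed Hilbert--Schmidt
operators $D_1,D_2$ and $0<s<1$,
\[
\E\|D_1RD_2\|_2^s\le C_s\|D_1\|_2^s\|D_2\|_2^s. \tag{6}
\]
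This is a known type of bound.$^{7,13}$ The law of $\zeta$ is invariant under a
common rotation, and $(1-\rho\zeta S_{YY})^{-1}$ has non-negative real part for
complex $|\rho|<1$. Kolmogorov's inequality and polarization therefore give
$\E|\langle\varphi,R\varphi'\rangle|^s\le C_s\|\varphi\|^s\|\varphi'\|^s$. To get
(6), take for $\varphi,\varphi'$ the images of independent standard Gaussian
vectors under $D_1^*,D_2$. The bound also places $D_1RD_2$ in a Hardy class, so
its limit as $\rho\uparrow1$ exists almost surely.

(ii) {\it Monotonicity.} Formula (5) is analytic in $\rho$ and equals $G_Z$ at
$\rho=0$. By subharmonicity, closing finitely many more sites cannot decrease
$\E\|1_yG_Z\Phi_X\|_2^s$, for a fixed finite $X$. Also $\E G_Z=G_\emptyset$ for
finite $Z$. Since $G_Z\to G$ strongly as $Z\uparrow\Z^2$, we get Lloyd's formula
$\E G=G_\emptyset$.

(iii) {\it Absorption.} Let $X^+$ be the set of sites within distance 1 of $X$.
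If all sites of $x^+$ are open and $(H_Z-z)\psi=\varphi$, then
\[
\|\psi\|_{(x)}\le\Pi\,\big(\|\Phi_{x^+}^*\psi\|+\|1_{x^+}\varphi\|\big), \tag{7}
\]
where $\|\cdot\|_{(x)}$ is the magnetic $H^2$ norm on the cell $x$. To see this,
move $x$ to 0 by a magnetic translation. On $Q$, the bracket in (7) controls
$(H_B-z)\psi$ in $L^2$, and by (2) it controls $\psi$ in $H^{-8}$. Interior
elliptic regularity then gains one derivative at a time, at a cost $C(1+|z|)$
for each of ten steps. The same estimate holds for the adjoint equation.

Let $I=\{x: x^+\subset Z^c\}$. Summing the square of (7) over $I$ and using (4)
gives
\[
\|1_IG_Z1_I\|+\|1_IG_Z\Phi_{Z^c}\|+\|\Phi_{Z^c}^*G_Z1_I\|\le\Pi. \tag{8}
\]
If a factor $1_I$ is replaced by $1_x$, $x\in I$, the bound holds in $\|\cdot\|_2$,
because the embedding $H^2\subset L^2$ on a cell is Hilbert--Schmidt. Opening
$x^+\cup y^+$ and restoring its closed sites by (5) and (6), we obtain for all
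$Z,x,y$
\[
\E\|1_yG_Z1_x\|_2^{1/4}\le\Pi. \tag{9}
\]

\head{A criterion for localization} The criterion is of finite-volume
type,$^{14}$ and it matters that its threshold does not depend on the scale. Tile
$\Z^2$ by $L\times L$ blocks, with $L\ge21$ odd. Let $X$ be a block, $Y$ the
ring of 8 blocks around it, $W$ the next ring of 16 blocks, and $O$ the rest. With
$S$ the scattering matrix of $H_\emptyset$, put
\[
t=2i\,\Phi_W^*G_Y\Phi_X=S_{WX}+S_{WY}R\,S_{YX},\qquad g=\|t\|_2^2. \tag{10}
\]
Thus $g$ is the Landauer conductance of the disordered ring $Y$ between the
absorbing contacts $X$ and $W$. By (8), $\|G_\emptyset\|\le\Pi$, so $S$ extends
continuously to real $z$ and (10) defines $g$ there too. We claim that there is
a bound $\Pi_0$ of type $\Pi$ such that, for $\operatorname{Im}z>0$,
\[
\E g^{1/8}\le1/\Pi_0\quad\Longrightarrow\quad
\E\|1_yG(z)1_x\|^{1/4}\le\Pi L^2\,2^{-|x-y|/2L}. \tag{11}
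\]

Fix $y$ and put $F(X)=\E\|1_yG_{X^c}\Phi_X\|_2^{1/4}$. By (9), $F\le\Pi L^2$.
Suppose $y\in O$. Let $\chi$ fall smoothly from 1 inside to 0 outside across the
middle layer of cells of $W$. The commutator $C_\chi=[H_\emptyset,\chi]$ is of
first order and acts only in the set $W_0$ of cells within distance 2 of that
layer. With $G'=G_{Y\cup O}$ we have
\[
G'\chi=\chi G_Y-G'C_\chi G_Y,\qquad (1-\chi)G'=G_O(1-\chi)-G_OC_\chi G'. \tag{12}
\]
Put $u=\|\Phi_W^*G_Y\Phi_X\|_2=\frac12g^{1/2}$ and $u'=\|1_yG_O\Phi_W\|_2$.
Apply (7) on $W_0$, and note that $\chi$ is constant on the support of any
orbital not contained in $W_0$. This gives
\[
\|C_\chi G_Y\Phi_X\|_2+\|\Phi_W^*\chi G_Y\Phi_X\|_2\le\Pi u,\qquad
\|1_yG_OC_\chi\|_2+\|1_yG_O(1-\chi)\Phi_W\|_2\le\Pi u'.
\]
From (12) and (8) we get $\|\Phi_W^*G'\Phi_X\|_2\le\Pi u$ and
$\|1_yG'\Phi_W\|_2\le\Pi u'$. Also
$1_yG'\Phi_X=-1_yG_OC_\chi1_{W_0}G'\Phi_X$, so one more use of (7) gives
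$\|1_yG'\Phi_X\|_2\le\Pi uu'$.

Now close $W$ by (5) and (6). The variables $u$ and $u'$ are independent, and
observation (ii) bounds the contribution of each block of $W$ to $\E u'^{1/4}$.
Hence
\[
F(X)\le\Pi\;\E g^{1/8}\sum_{X'\subset W}F(X').
\]
If $16\,\Pi\,\E g^{1/8}\le\frac12$, iteration gives
$F(X)\le\Pi L^2\,2^{-\dist(X,y)/2L}$. Finally centre $X$ at $x$. For $y\notin X$
the adjoint of (7) gives $\|1_yG_{X^c}1_x\|\le\Pi\|1_yG_{X^c}\Phi_X\|$. Closing
$X$ by (5), (6) and (8) proves (11). For $y\in X$ it follows from (9).

We also need to know how $t$ depends on $S$. Let $S,\tilde S$ be contractions on
the orbitals of $\Lambda=X\cup Y\cup W$, each within $\Pi L^2$ of the identity in
$\|\cdot\|_2$. Then
\[
\E\|t-\tilde t\|_2^{1/4}\le\Pi L\,\|S-\tilde S\|_1^{1/4}. \tag{13}
\]
Indeed, $R-\tilde R=R(S-\tilde S)_{YY}\tilde R$. Write $(S-\tilde S)_{YY}$ as a
product of two Hilbert--Schmidt operators, and use the Cauchy--Schwarz inequality
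and (6) with $s=\frac12$. The other terms of $t-\tilde t$ are bounded directly
or by (6).

By (13), $\E g^{1/8}$ is continuous in $z$ up to the real axis. If it is below
$1/\Pi_0$ at a real $E$ for even one $L$, then $E$ is localized by (11). Since
$\E g\ge(\E g^{1/8})^8$, this proves (C).

\head{The arithmetic of ports} Here we prove a statement about matrices, and all
constants are absolute. Let $S$ be a finite {\it symmetric} unitary matrix. Its
indices, called ports, sit on the sites of the torus $(\Z/7L\Z)^2$, which
contains $\Lambda$. Put $T_{ab}=|S_{ab}|^2$, and suppose that for some
$\gamma\ge1$ and every site $x$
\[
\sum_{a\ {\rm at}\ x}\ \sum_bT_{ab}\dist(a,b)^3\le\gamma. \tag{14}
\]
Close the ports of $Y$ with independent uniform phases and define $g$ by (10).
We shall show that
\[
\E g^{1/8}\le C\gamma N^{-1/8}\qquad\text{if }N\ge2\gamma\text{ and }
\ln L\ge N^{900}. \tag{15}
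\]
The idea is to close the ports gradually, in an order of our choosing. A
Dirichlet energy decreases on average at each step. Interference forces a
definite decrease on every scale on which the ring still conducts, and there can
be only so many such scales.

(i) {\it Moves.} Call a port of $Y$ {\it active} until it is closed. Put a beam
splitter of reflection amplitude $\zeta$, $|\zeta|\le1$, in front of an active
port $j$. With $r=S_{jj}$, $w=\zeta/(1-\zeta r)$ and
$\tau=\sqrt{1-|\zeta|^2}/(1-\zeta r)$, the new symmetric unitary matrix is
\[
S'_{ab}=S_{ab}+wS_{aj}S_{jb},\quad S'_{aj}=\tau S_{aj},\quad
S'_{jj}=\frac{r-\bar\zeta}{1-\zeta r}\qquad(a,b\ne j). \tag{16}
\]
Note that $|\tau|^2=|1+rw|^2-|w|^2$. If $|\zeta|=1$, the port is closed and we
delete it. The values $|\zeta|<1$ correspond to the region
$\Omega=\{|w|<|1+rw|\}$. This is a disc or a half-plane which contains
$|w|<\frac12$ and has a boundary point with $|w|\le1$.

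We choose $w$ by running a planar Brownian motion from 0. In a {\it small move}
it is stopped at $|w|=\frac14$. In a {\it large move} it is stopped on leaving
$\Omega\cap\{|w|<2\}$. In both cases $\E w=0$. At least a third of the circle
$|w|=2$ lies outside $\Omega$, so a large move closes the port with probability at
least $\frac13$.

Moves do not bias the final result. Closing $j$ in $S'$ with a uniform phase $u$
is the same as closing it in $S$ with $\zeta'=(u+\zeta)/(1+\bar\zeta u)$. For
integers $k\ge1$ we have $\E\zeta'^k=\E\zeta^k=0$, because $\zeta=w/(1+rw)$ is
bounded and analytic on $\Omega$ and vanishes at 0. So $\zeta'$ is uniform. Since
closures of different ports commute, any adaptive sequence of moves that almost
surely closes all of $Y$ gives $g$ its correct law.

(ii) {\it Energies.} For a real function $v$ on the ports, regarded also as a
diagonal matrix, put
\[
e_j(v)=\sum_aT_{aj}(v_a-v_j)^2,\qquad \cE(v)=\tfrac12\sum_je_j(v),\qquad
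K=S^*vS-v.
\]
For vector-valued $v$ we add the energies of the components. Since $SK=vS-Sv$,
\[
(v_a-v_j)S_{aj}=\sum_kS_{ak}K_{kj},\qquad e_j(v)=\sum_k|K_{kj}|^2. \tag{17}
\]
The quadratic form of $K$ is the sum of $v_a$ times the net outgoing flux at $a$,
and a beam splitter conserves flux. A move at $j$ therefore gives $K'=J^*KJ$,
where $J$ expresses the old incoming amplitudes through the new ones:
$J|b\rangle=|b\rangle+wS_{jb}|j\rangle$ for $b\ne j$, and
$J|j\rangle=\tau|j\rangle$. Thus, for $a,b\ne j$,
\[
K'_{ab}=K_{ab}+wS_{jb}K_{aj}+\bar w\bar S_{ja}K_{jb}
+|w|^2\bar S_{ja}S_{jb}K_{jj},\qquad e_b'\le C(e_b+e_j). \tag{18}
\]

Shift $v$ so that $v_j=0$, and insert (16) in
$\cE=\sum v_a^2-\sum T_{ab}v_av_b$. The result is the identity of Ref.~7,
extended to partial closure:
\[
\cE'-\cE=-2\operatorname{Re}\Big(w\sum_{a,b}v_aS_{aj}\bar S_{ab}S_{jb}v_b\Big)
-|w|^2K_{jj}^2 .
\]
The double sum and $K_{jj}^2$ are each at most $e_j(v)$ in modulus. So, for one
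move,
\[
\E\,\cE'(v)=\cE(v)-K_{jj}^2\,\E|w|^2,\qquad |\cE'(v)-\cE(v)|\le8e_j(v). \tag{19}
\]

Shrink the torus by the factor $L$ and embed it in $\mathbb R^4$ as a product of
two circles. Let $\xi_a$ be the position of port $a$, so that $|\xi_a-\xi_b|$ is
comparable to $\dist(a,b)/L$. From now on $e_j=e_j(\xi)$ and $\cE=\cE(\xi)$. We
follow two more quantities. The first measures long jumps:
\[
\cE_3=\sum_{a,b}T_{ab}|\xi_a-\xi_b|^3 .
\]
The second measures crowding on a scale $h$, with $1/L\le h\le1$. Take a maximal
$h$-separated set of points $c_\alpha$ on the embedded torus. Let $v_\alpha$ be
$\xi-c_\alpha$ times a radial cutoff that falls linearly from 1 at distance $3h$
from $c_\alpha$ to 0 at distance $4h$. Put
\[
\cC_h=\sum_\alpha\cE(v_\alpha)^2 .
\]
By (14), the initial values satisfy $\cE\le C\gamma$, $\cE_3\le C\gamma/L$ and
$\cE(v_\alpha)\le C\gamma h^2$, so that $\cC_h\le C\gamma^2h^2$. For one move at
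$j$,
\[
\E\,\cE_3'\le\cE_3+Ce_j^{3/2},\qquad \E\,\cC_h'\le\cC_h+Ce_j^2. \tag{20}
\]
For the first bound put $\kappa=\E|w|^2$ and $y_a=|\xi_a-\xi_j|$. By (16),
$\E T'_{ab}=T_{ab}+\kappa T_{aj}T_{jb}$ and
$\E T'_{aj}=T_{aj}-\kappa T_{aj}(1-T_{jj})$. Use $|\xi_a-\xi_b|\le y_a+y_b$. The
pure cubes cancel, leaving $6\kappa e_j\sum_aT_{aj}y_a\le24e_j^{3/2}$. The second
bound follows from (19) and $\sum_\alpha e_j(v_\alpha)\le Ce_j$.

(iii) {\it Interference.} Fix a level $\mu>0$ and the thresholds
\[
\delta_1=N^{-14},\qquad\delta_2=N^{-90},\qquad\delta=N^{-105}.
\]
A pair $(a,k)$ of active ports, possibly equal, is an {\it $\varepsilon$-link}
if $|S_{ak}|\ge\varepsilon$ and $e_a,e_k\le\mu/\varepsilon$. A {\it fork} consists
of two $\delta$-links $(a,j)$ and $(a,k)$, with $j\ne a$, such that
$|K_{kj}|\ge\delta\sqrt\mu$ for some component $v$ of $\xi$. Given a fork, at most
three small moves lower $\cE$ by at least $c\delta^6\mu$ on average. There are three
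cases.

If $k=j$, move at $j$ and use (19).

If $k=a$, move at $j$ and then at $k$. By (18), the first move turns $K_{kk}$ into
a constant plus $2\operatorname{Re}(wS_{jk}K_{kj})$. Its mean square is at least
$|S_{jk}K_{kj}|^2/8$. By (19), the second move then loses on average at least
$|S_{jk}K_{kj}|^2/128\ge\delta^4\mu/128$.

If $a,j,k$ are distinct, move at $a$, $j$ and $k$ in turn. When
$|K_{aa}|\ge\delta\sqrt\mu$, the first move already suffices. Otherwise consider
$K'_{kj}$ and $S'_{jk}$ after that move. Both are trigonometric polynomials of
degree at most one in $\arg w$. By (18), the first has a coefficient of modulus
at least $\delta\sqrt\mu/2$. By (16), the second has one of modulus at least
$\delta^2/4$. A product of non-zero trigonometric polynomials is non-zero, so
compactness of the unit sphere gives $\E|S'_{jk}K'_{kj}|^2\ge c\delta^6\mu$. The
last two moves now act as in the preceding case.

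By (18), each of these moves is made at a port whose energy is at most
$C\mu/\delta$.

(iv) {\it Order of closing.} We proceed in stages with $\mu=\mu_i=2^i$. We start
at a level so low that $n\mu\le1$, where $n$ is the number of active ports. Within
a stage we repeat the following rule. If some active port has $e_j\le\mu$, make
a large move there. If not, and there is a fork, make its small moves. If there
is neither, the stage ends.

Let $\Delta_i\ge0$ be the mean loss of $\cE$ in stage $i$, so that
$\sum\Delta_i\le C\gamma$. At the start of each later stage all active ports have
$e_j>\mu/2$, and hence $\E n\le C\gamma/\mu$. The mean number of large moves in a
stage is at most $3\E n$, and the mean number of forks used is at most
$C\Delta_i/(\delta^6\mu)$. In particular each stage ends almost surely. Summing over
all moves up to the end of stage $i$, we find for $q=\frac32$ and $q=2$
\[
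\E\sum_{\rm moves}e_j^q\le C\mu_i^{q-1}(\gamma+\delta^{-8}\bar\Delta_i),\qquad
\bar\Delta_i=\sum_{i'\le i}2^{-(i-i')/2}\Delta_{i'} .
\]
Now $\sum\bar\Delta_i\le C\gamma$. Since $\ln L\ge N^{900}$, there are more than
$\delta^{-8}=N^{840}$ stages with $L^{-2}\le\mu_i\le\delta^3$. One of them has
$\bar\Delta_i\le C\gamma\delta^8$. We stop at the end of this stage, whose index is
not random.

At that time (19) and (20) give $\E\cE\le C\gamma$, $\E\cE_3\le C\gamma\sqrt\mu$,
and $\E\cC_h\le C\gamma^2h^2$ for $\sqrt\mu\le h\le1$. Therefore, with probability
at least $1-C\gamma/N$,
\[
\cE\le N,\qquad\cE_3\le N\sqrt\mu,\qquad
\cC_h\le N^2h^2\ \text{ for }h=\sqrt{\mu/\delta_1},\ \sqrt{\mu/\delta_2}. \tag{21}
\]
Moreover there is no fork, and every active port has $e_j>\mu$. On the event
(21) this gives $n\le2N/\mu$.

(v) {\it The count.} Assume (21). Let $\varepsilon$ be $\delta_1$ or $\delta_2$,
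and put $h=\sqrt{\mu/\varepsilon}$, so that $h\le\varepsilon$. Let $\cM(\varepsilon)$
be the total weight $\sum T_{ak}$ of the pairs with $a$ active that are not
$\varepsilon$-links. Call an active port $j$ {\it regular} if pairs longer than $h$
contribute at most $\mu/2$ to $e_j$. If $n_\alpha$ regular ports lie within $2h$
of $c_\alpha$, then $n_\alpha\mu/2\le2\cE(v_\alpha)$. Hence
\[
\sum_\alpha n_\alpha^2\le16N^2h^2/\mu^2=16N^2/(\varepsilon\mu). \tag{22}
\]
We count the ways in which a pair can fail to be a link.
\begin{itemize}
\item[(a)] Pairs longer than $h$ have weight at most
$\cE_3/h^3\le N\varepsilon^{3/2}/\mu$.
\item[(b)] At most $2N\varepsilon/\mu$ ports have $e_j>\mu/\varepsilon$.
\item[(c)] At most $2\cE_3/(h\mu)\le2N\varepsilon^{1/2}/\mu$ active ports are not
regular.
\item[(d)] The regular ports within $h$ of a port outside $Y$ lie in $C/h$ of the
balls. By (22) and the Cauchy--Schwarz inequality, they number at most
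$CNh^{1/2}/\mu$.
\item[(e)] The number of pairs of regular ports within $h$ of each other is bounded
by (22). Those with $|S_{ak}|<\varepsilon$ have weight at most
$16N^2\varepsilon/\mu$.
\end{itemize}
Every row and column of $T$ has sum 1, so these five estimates give
\[
\cM(\varepsilon)\le CN^2\varepsilon^{1/2}/\mu. \tag{23}
\]

We can now bound $\sum_{j\ \rm active}e_j$. By H\"older's inequality, the pairs that
are not $\delta_1$-links contribute at most
\[
\cM(\delta_1)^{1/3}\cE_3^{2/3}\le CN^{4/3}\delta_1^{1/6}=C/N .
\]
For a $\delta_1$-link $(a,j)$ with $a\ne j$, split the sum over $k$ in (17). At most
$\delta_2^{-2}$ ports $k$ form a $\delta_2$-link with $a$. Each has
$|K_{kj}|<\delta\sqrt\mu$, because there is no fork. Let $m_a$ be the sum of
$T_{ak}$ over the remaining $k$. The Cauchy--Schwarz inequality gives
\[
T_{aj}|\xi_a-\xi_j|^2\le C\big(\delta_2^{-2}\delta^2\mu+m_a\mu/\delta_1\big).
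\]
Each $a$ has at most $\delta_1^{-2}$ such partners $j$, and
$\sum_{a\ \rm active}m_a=\cM(\delta_2)$. By (23), the links contribute at most
$C\delta_1^{-2}(N\delta_2^{-2}\delta^2+N^2\delta_2^{1/2}\delta_1^{-1})\le C/N$.
Altogether,
\[
\sum_{j\ \rm active}e_j\le C/N. \tag{24}
\]

Finally take $v_a=\min\{1,\dist(a,X)/L\}$. Two ports outside $Y$ with different
values of $v$ are at least $L$ sites apart. On the event (21), it follows from (24)
that $\cE(v)\le C/N+C\cE_3\le C/N$. Close the remaining ports by large moves. By
(19) this does not raise $\cE(v)$ on average, and at the end $\cE(v)\ge g$. So the
event (21) contributes at most $C/N$ to $\E g$. The same argument, applied from the
start, gives $\E g\le C\gamma$. By H\"older's inequality,
\[
\E g^{1/8}\le(C/N)^{1/8}+(C\gamma)^{1/8}(C\gamma/N)^{7/8},
\]
which proves (15).

\head{Switching on the field} Let $|E|\le M$, so that $\Pi$ now means $CM^C$. We
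take $L$ much larger than all these bounds. Let $\tilde H$ be the operator
$H_\emptyset$ at $B=0$ on the torus of side $7L$, with only finitely many orbitals
$f_m$ kept. Choose them so that the discarded ones have $\sum\|f_m\|^2\le L^{-20}$.

The proof of (8) applies on the torus, and the truncation is a small
perturbation. So $\tilde G=(\tilde H-E)^{-1}$ has norm at most $\Pi$ from $L^2$ to
$H^2$. Conjugation by a smooth exponential weight of rate $\theta\le1$ changes
$\tilde H$ by an operator of norm $C\theta$ from $H^1$ to $L^2$. The Combes--Thomas
argument$^{15}$ therefore gives
\[
\|1_x\tilde G1_y\|+\|1_x\nabla\tilde G1_y\|\le\Pi e^{-\dist(x,y)/\Pi}. \tag{25}
\]
The finite matrix $\tilde S=1+2i\tilde\Phi^*\tilde G\tilde\Phi$ is unitary, because
(4) is an equality at real energy. It is symmetric, because $B=0$ and the orbitals
are real. By (25) it satisfies (14) with $\gamma=\Pi$, so (15) applies to it.

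Now let $B\le L^{-12}$ and $|z-E|\le L^{-12}$. Let $\chi$ be a smooth cutoff equal
to 1 on the square of side $6L$ concentric with $\Lambda$, and to 0 outside the
square of side $6L+2$. Then
\[
\chi\tilde G-G_\emptyset\chi
=G_\emptyset\big([\tilde H,\chi]+(H_\emptyset-\tilde H-z+E)\chi\big)\tilde G .
\]
Multiply on both sides by $1_{\Lambda^+}$. The commutator term is exponentially
small by (25). The other operator in the bracket has norm at most $CL^{-10}$ from
$H^1$ to $L^2$, since $|A|\le CBL$ on the support of $\chi$ when $\Lambda$ is centred
at the origin. Thus
$\|1_{\Lambda^+}(G_\emptyset-\tilde G)1_{\Lambda^+}\|\le\Pi L^{-10}$.

Let $\tilde\Phi$ vanish on the discarded orbitals. We have $\|\Phi_\Lambda\|_2\le CL$
and $\|\Phi_\Lambda-\tilde\Phi_\Lambda\|_2\le CL^{-9}$, and hence
$\|S-\tilde S\|_1\le\Pi L^{-8}$ on $\Lambda$. By (13) and (15),
\[
\E g^{1/8}\le\Pi\,(N^{-1/8}+L^{-1}).
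\]
Choose $N=CM^C$ with $C$ large, and let $L$ be the least odd integer above
$\exp(N^{900})$. The criterion (11) is then met. We conclude that
\[
[-M,M]\ \text{is localized whenever}\ B\le\exp(-CM^C). \tag{26}
\]

\head{The plateaus} At large $|z|$ the orbitals scatter weakly, and we adapt
Aizenman's weak-disorder argument.$^{10}$ We allow the potential $\vartheta V$ with
any $0\le\vartheta\le1$. Let $G^0=(H_B-z)^{-1}$ with $|z|\ge1$, and let $d$ be the
distance from $z$ to the spectrum of $H_B$. Put $d_1=\min(d,1)$ and
$\theta=c\min(1,d/\sqrt{|z|})$. Since $\|(-i\nabla-A)G^0\|\le C\sqrt{|z|}/d$, the
Combes--Thomas argument gives $\|1_xG^01_y\|\le Cd^{-1}e^{-2\theta|x-y|}$.

For $p=(x_p,m)$ put $\beta_p=\|f_m\|_{H^2}$. The identity
$G^0=-z^{-1}-z^{-2}H_B+z^{-2}H_BG^0H_B$ gives
\[
|\langle f_p,G^0f_q\rangle|\le C\beta_p\beta_q\,k(x_p-x_q),\qquad
k(x)=\frac{\mathbf 1_{|x|\le1}}{|z|}+\frac{e^{-2\theta|x|}}{|z|^2d}.
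\]
Take $s=\frac34$ and $\operatorname{Im}z>0$. Then
$X_p=\beta_p^{-s}\,\E\|\langle f_p|G1_y\|^s$ is bounded in $p$. The vector
$\langle f_q|G1_y$ depends on $\omega_q$ only through a scalar factor
$(\omega_q-\omega_*)^{-1}$, with $\omega_*$ independent of $\omega_q$, or not at all.
The averages of $|\omega|^s|\omega-\omega_*|^{-s}$ and of $|\omega-\omega_*|^{-s}$ are
both comparable to $(1+|\omega_*|)^{-s}$. So an extra factor $|\omega_q|^s$ in $X_q$
costs only a constant.

We now use $G=G^0-\vartheta G^0VG$. This is legitimate because $\|V_x\|$ almost surely
grows at most polynomially. It gives
\[
X_p\le Cd^{-s}e^{-\theta|x_p-y|}+C\sum_q\beta_q^{2s}\,k(x_p-x_q)^sX_q .
\]
The kernel on the right, summed with the weight $e^{\theta|x_p-x_q|}$, is at most
\[
C\big(|z|^{-3/4}+|z|^{-3/2}d^{-3/4}\theta^{-2}\big)\le C|z|^{-1/2}d_1^{-11/4}.
\]
This is below $\frac12$ provided that
\[
|z|\ge C_1d_1^{-6}, \tag{27}
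\]
with $C_1$ large and independent of $B$. Iteration then gives
$X_p\le Cd^{-s}e^{-\theta|x_p-y|}$. One more use of the resolvent identity gives
\[
\E\|1_x(G-G^0)1_y\|^{3/4}\le C\theta^{-2}d^{-3/2}e^{-\theta|x-y|}. \tag{28}
\]
Hence all $E<-C_1$ are localized, and so are the intervals $|E-2lB|\le B/2$ of (B).

\head{The Hall integer} We adapt the index argument of Refs.~6 and 12 to the
unbounded potential (1). Fix $B$. We show that $\sigma_H$ is defined and constant
along two kinds of path. In the first, $E$ runs over a compact interval of
localized energies, with $\vartheta=1$. In the second, $E$ is fixed and satisfies
(27), and $\vartheta$ runs from 0 to 1.

Uniformly along either path, and for all $\eta>0$,
\[
\E\big\|1_x[G(E+i\eta)-G^0(-1+i\eta)]1_y\big\|
\le C\min(\eta^{-3/4},\eta^{-7/4})\,e^{-c|x-y|}. \tag{29}
\]
On the second path, and for large $\eta$ on the first, this follows from (28), the
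bound $\|G\|\le1/\eta$ and the resolvent identity for $G^0$. For $\eta\le\eta_0$ on the
first path, with $\eta_0$ small, it follows from (3) and $\|G\|\le1/\eta$. For the
remaining $\eta$ note that $\ln\E\|1_xG(z)1_y\|^{1/4}$ is subharmonic and bounded
above on $\operatorname{Im}z\ge\eta_0$. It is at most $C-c|x-y|$ on a fixed boundary
segment, so the two-constants theorem gives the decay.

By (29), a given $E$ on the path is almost surely not an eigenvalue. Therefore
\[
P=-\frac1{2\pi}\int_{-\infty}^{\infty}[G(E+i\eta)-G^0(-1+i\eta)]\,d\eta,\qquad
\E\|1_xP1_y\|\le Ce^{-c|x-y|}.
\]
For fixed $\eta$, the block $1_xG1_y$ is norm continuous in probability along the
path. This follows from the resolvent identity, together with the bound on $X_q$
when $\vartheta$ varies. By (29) and dominated convergence, each $1_xP1_y$ is norm
continuous in the mean.

Next, $\E\Tr1_0P1_0$ is bounded along the path. By Lloyd's formula,
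\[
\E\Tr1_0\operatorname{Im}G(z)1_0
=\vartheta\|\Phi_{\{0\}}^*G_\emptyset\|_2^2
+\operatorname{Im}z\,\|G_\emptyset1_0\|_2^2, \tag{30}
\]
where the absorption in $G_\emptyset$ is multiplied by $\vartheta$, and we used
translation covariance in the first term. At $z=i$ this is bounded, which controls
every bounded energy interval. On the real half-line $z\le-1$ it shows that the
density of states is at most $C/z^2$.

Let $D$ be $P$, or the difference of two such projections. From
$\|\cdot\|_3^3\le\|\cdot\|\,\|\cdot\|_2^2$ and H\"older's inequality,
$\E\|1_yD1_0\|_3^{5/2}\le C(\E\|1_yD1_0\|)^{1/6}$. Also
\[
\|1_{x+y}[U,D]1_x\|_3\le C\,\frac{1+|y|}{1+|x|}\,\|1_{x+y}D1_x\|_3 .
\]
For fixed $y$ these blocks have orthogonal domains and orthogonal ranges, and
$\sum_x(1+|x|)^{-5/2}$ converges. Hence
\[
\big(\E\|[U,D]\|_3^{5/2}\big)^{2/5}\le C\sum_y(1+|y|)\big(\E\|1_yD1_0\|\big)^{1/15}.
\]
Thus $P-UPU^*$ almost surely has finite $\|\cdot\|_3$ norm, and it is continuous
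in probability in that norm.

Avron, Seiler and Simon$^{12}$ showed that $PUP$ is then Fredholm, with index equal
up to a fixed sign to $\Tr(P-UPU^*)^3$. They also showed that each clean Landau
level contributes 1. Moving the centre of $U$ changes $PUP$ by a compact
operator, because each $1_xP$ is compact. By ergodicity the index is almost surely
a non-random integer. Being continuous in probability, it is constant along the
path.

The second kind of path gives $\sigma_H=0$ for $E<-C_1$, and $\sigma_H=l$ on the
intervals of (B). The first kind, with (26) for $M>C_1$, extends $\sigma_H=0$ to all
$E\le M$. This proves (A). If all energies between the plateaus $l$ and $l+1$ were
localized, the two plateaus would have equal $\sigma_H$. So an extended energy
lies between them, which proves (B) and completes the proof of the theorem.

\head{The end of the saw-tooth} We return to the question of Ref.~1, where the
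electron density $n_e=\E\Tr1_0P1_0$ is held fixed. By (30), this density is a
finite and continuous function of the Fermi energy $E_F$. For each integer $k$, a
cell contains $k^2$ normalized smooth functions $\varphi$ with disjoint supports and
$\|H_B\varphi\|\le Ck^2$. With probability at least $\frac12$ they all have
$\|H\varphi\|\le C'k^2$, and then $\|(1-P)\varphi\|\le\frac12$ once $E_F\ge2C'k^2$. It
follows that $E_F\le C(1+n_e)$ uniformly in $B$. By (A), no extended energy lies
below $E_F$ in a weak field:
\[
n^E(B)=0\quad\text{and}\quad\sigma_H=0\qquad\text{for }
B\le\exp\big(-C(1+n_e)^C\big).
\]
The saw-tooth therefore ends at a non-zero field, for every density and every
strength of disorder.

The theorem also shows why the two scenarios are hard to tell apart. In a bounded
range of energies, any disorder localizes all states once $B$ is small enough,
as in scenario (ii). Yet by (B), no strength of disorder removes the extended
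states from the whole spectrum.

In summary, the extended states of the model (1) exist however weak the field,
conduct on all scales, and move to infinite energy as $B\to0$. The proof uses the
Lorentzian law and the separable form of the potential, and it does not cover
bounded local potentials. Our two bounds on the lowest extended energy are far
apart, so they do not test the rate predicted in Ref.~2. Whether each Hall step
occurs at a single energy also remains open.

\bigskip\noindent{\bf References}
\begin{enumerate}
\item V. Srivastava, {\it Arithmetic of the integer quantum Hall effect}, arXiv
preprint (April 1998).
\item D.E. Khmelnitskii, Phys. Lett. {\bf106A}, 182 (1984); R.B. Laughlin, Phys.
Rev. Lett. {\bf52}, 2304 (1984).
\item D.Z. Liu, X.C. Xie and Q. Niu, Phys. Rev. Lett. {\bf76}, 975 (1996); D.N.
Sheng and Z.Y. Weng, {\it ibid.} {\bf78}, 318 (1997).
\item T.V. Shahbazyan and M.E. Raikh, arXiv:cond-mat/9502059; F.D.M. Haldane and
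K. Yang, Phys. Rev. Lett. {\bf78}, 298 (1997); M.M. Fogler,
arXiv:cond-mat/9712070.
\item K. Yang and R.N. Bhatt, Phys. Rev. Lett. {\bf76}, 1316 (1996); Th. Koschny and
L. Schweitzer, arXiv:cond-mat/0407584; V.V. Mkhitaryan, V. Kagalovsky and M.E.
Raikh, Phys. Rev. Lett. {\bf103}, 066801 (2009).
\item F. Germinet, A. Klein and J.H. Schenker, Ann. Math. {\bf166}, 215 (2007), and
arXiv:0812.0392. For unbounded couplings see F. Germinet, A. Klein and B. Mandy,
arXiv:0902.4300.
\item OpenAI, {\it Pure-Point Spectrum for the Two-Dimensional Anderson Model at
Every Positive Disorder}, preprint (23 September 2026), github.com/openai/math.
The plan of driving a port energy to zero and then passing to fractional moments
is from this work. Its vanishing step uses a different, qualitative argument.
\item C. Sabot, arXiv:2611.27863.
\item P. Lloyd, J. Phys. C {\bf2}, 1717 (1969).
\item M. Aizenman and S. Molchanov, Commun. Math. Phys. {\bf157}, 245 (1993); M.
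Aizenman, Rev. Math. Phys. {\bf6}, 1163 (1994).
\item B. Simon and T. Wolff, Commun. Pure Appl. Math. {\bf39}, 75 (1986). If
$\|(H-E-i0)^{-1}f\|<\infty$ for almost every $E$ in an interval, then for almost
every $\omega$ the spectral measure of $f$ for $H+\omega|f\rangle\langle f|$ is pure
point there.
\item J.E. Avron, R. Seiler and B. Simon, Commun. Math. Phys. {\bf159}, 399 (1994);
J. Bellissard, A. van Elst and H. Schulz-Baldes, J. Math. Phys. {\bf35}, 5373 (1994);
M. Aizenman and G.M. Graf, J. Phys. A {\bf31}, 6783 (1998).
\item M. Aizenman, A. Elgart, S. Naboko, J.H. Schenker and G. Stolz, Invent. Math.
{\bf163}, 343 (2006), Lemma 3.1.
\item M. Aizenman, J.H. Schenker, R.M. Friedrich and D. Hundertmark, Commun. Math.
Phys. {\bf224}, 219 (2001).
\item J.M. Combes and L. Thomas, Commun. Math. Phys. {\bf34}, 251 (1973).
\end{enumerate}
\end{document}
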